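# The Dynamical Exponent of Random Quantum Ising Ladders Is Infinite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the ferromagnetic transverse-field Ising model on a strip of arbitrary width, with independent random couplings and fields. This class contains ladders and finite-range chains, which are not free-fermion models. We prove that at the critical point the gap of a system of length $L$ is smaller than any power of $L$, with probability tending to one. This confirms the prediction of an infinite dynamical exponent. The disorder may be arbitrarily weak, provided its law has a polynomial tail at zero, and the interactions that break integrability need not be small.

## 1. Introduction

At an ordinary quantum critical point, the gap of a system of length $L$ closes like $L^{-z}$, where $z$ is the dynamical exponent. Fisher [9] found that randomness destroys this scaling in the transverse-field Ising chain: the logarithm of the gap is of order $-\sqrt L$, so that $z=\infty$. The nearest-neighbor chain reduces to free fermions, but the phenomenon is expected to be universal in one dimension. Two families of models provide the natural test.

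- In a *ladder*, finitely many chains are coupled side by side. Renormalization group computations place these systems in the class of the single chain [16, 19].
- In a *finite-range chain*, spins also interact beyond nearest neighbors. The Jordan–Wigner transformation then produces interacting fermions.

We show here that $z=\infty$ for both families, even when the disorder is weak.

### 1.1. Review of the model

Fix $W\ge1$. The vertex set is $\mathbb Z\times\{1,\dots,W\}$, and $\{x\}\times\{1,\dots,W\}$ is called *cell* $x$. The edge set is shift invariant. It consists of a connected graph inside each cell and a non-empty set of edges, called a *link*, between any two consecutive cells.

An *interval* $I$ is a finite union of $|I|$ consecutive cells. Its *left ports* (resp. *right ports*) are its vertices having a neighbor to the left (resp. right) of $I$.

Vertices carry fields $h_v\in(0,1]$ and edges carry couplings $J_e=\lambda j_e$, with $j_e\in(0,1]$ and $\lambda>0$. Under $\mathbb P$ the variables $h_v,j_e$ are independent, with shift-invariant laws. We assume that for some $c>0$ and $\kappa<\infty$ each of them, say $X$, satisfies

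$$\mathbb P(X\le\varepsilon)\ge c\,\varepsilon^{\kappa}\quad\forall\varepsilon\in(0,1],\qquad \mathbb E|\log X|^4<\infty. \tag{1.1}$$

**Remark 1.1.** The standard example is the law with density $\kappa x^{\kappa-1}$ on $(0,1]$, which approaches the clean model as $\kappa\to\infty$. One may also set each variable to $1$ except on an event of arbitrarily small probability, where it is uniform. A chain of range $r$ is covered by grouping $r$ consecutive spins in a cell.

Writing $\sigma_v$ for the Pauli matrix $\sigma^z_v$, the Hamiltonian of an interval is

$$H_I=-\sum_{uv\subset I}J_{uv}\sigma_u\sigma_v-\sum_{v\in I}h_v\sigma^x_v .$$

It commutes with $P=\prod_v\sigma_v^x$. Its ground state $\psi_0$ is even, with energy $E_0$. We let $E_0+\Delta_I$ be the lowest odd energy. By Lemma 2.1 below, $\Delta_I$ is the spectral gap. The correlation and susceptibility matrices are

$$\mathcal C^I_{uv}(t)=\langle\psi_0,\sigma_ue^{-|t|(H_I-E_0)}\sigma_v\psi_0\rangle,\qquad G^I_{uv}=\int_{\mathbb R}\mathcal C^I_{uv}(t)\,dt .$$

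The same definitions apply to any *network*, that is, a finite connected graph with positive fields and couplings.

The spontaneous magnetization $m_v$ is the limit as $L\to\infty$ of the ground-state expectation of $\sigma_v$ in $[-L,L]$, with all outside spins frozen to $+1$. It is non-decreasing in $\lambda$. The critical point is

$$\lambda_c:=\sup\{\lambda:\ m_v=0\ \text{a.s. for all }v\}.$$

It is finite by comparison with a nearest-neighbor chain [2, 20], and positive by Remark 5.2.

The Harris criterion [12] predicts that weak disorder destabilizes the clean critical point, but it does not say what replaces it. Fisher's renormalization scheme is accurate only once the disorder is broad. Finite dynamical exponents have been reported for weakly disordered clock and Ashkin–Teller chains [5], and they occur in the Ising chain itself when couplings and fields are correlated [21]. The effect of interactions on Fisher's fixed point has also been debated, for the related Majorana chain [7, 15].

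On the rigorous side, percolation methods describe the model away from criticality [2, 4], and [6] gives a general bound on correlation lengths. As far as we know, the existing estimates on the critical gap rely on free fermions; see for instance [22].

### 1.2. The main results

**Theorem 1.2.** *For every model as above and every $\lambda\ge\lambda_c$, in particular at $\lambda=\lambda_c$,*

$$\lim_{L\to\infty}\mathbb P\big(\Delta_{[1,L]}\ge L^{-A}\big)=0\qquad\forall A<\infty .$$

Let $\mathcal C(t)$ and $\chi$ be the increasing limits, as $I$ exhausts the strip, of $\sum_v\mathcal C^I_{vv}(t)$ and $\sum_vG^I_{vv}$, where $v$ runs over cell $0$.

**Corollary 1.3.** *At $\lambda=\lambda_c$ one has $\mathbb E\,\mathcal C(t)=t^{-o(1)}$ as $t\to\infty$, and $\mathbb E[\chi^s]=\infty$ for every $s>0$.*

**Remark 1.4.** The finer prediction that $-\log\Delta_{[1,L]}$ is of order $\sqrt L$ at $\lambda_c$ is not proved here. Our method also does not cover disorder that is bounded away from zero.

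### 1.3. Organization and main ideas

Section 2 collects correlation inequalities. Sections 3 and 4 study two kinds of rare intervals, Section 5 gives a finite-size criterion for $\lambda<\lambda_c$, and Section 6 completes the proofs.

The argument is a rare-stretch strategy, of the kind introduced for disordered polymers in [3, 10]. A *trap* of depth $n$ keeps its magnetization for a time $e^n$. A *barrier* of depth $n$ attenuates correlations by a factor $e^{-n}$. Let $e^{-\alpha_*n}$ and $e^{-\beta_*n}$ be the best probabilities with which they can be produced.

Suppose that gaps at scale $L$ are only polynomially small. Consider traps, or barriers, whose depth is a large multiple of $\log L$, separated by typical intervals of length about $\sqrt L$. Each separating interval multiplies the lifetime of a row of traps by at least a certain factor $Y$. It multiplies the transmission of a row of barriers by at most the *same* factor, up to $L^{o(1)}$.

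According to whether $Y\ge1$ or $Y<1$ is typical, separation therefore costs nothing for one of the two kinds of stretches. It also gains entropy, since each stretch now has $\sqrt L$ possible positions. By optimality, $\alpha_*=0$ or $\beta_*=0$. The first alternative contradicts the assumption on the gaps, and the second implies $\lambda<\lambda_c$. We never need to compute $Y$.

The appearance of one factor in both estimates is due to the following monotonicity, which we deduce from Ginibre's inequality [11].

**Theorem 1.5.** *In any network and for any vertices $z,y$, the product $h_zG_{zy}$ is a non-increasing function of $h_z$.*

Throughout, $c$ and $C$ are positive constants that may depend on the graph, the disorder laws and $\lambda$. We write $\|G\|$ for the largest row sum of $G$. We write $\Gamma(I)$ for the maximum of $G^I_{uv}$ over left ports $u$ and right ports $v$ of $I$.

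## 2. Correlation Inequalities

### 2.1. Classical tools

By Trotter's formula, a network is the limit as $\delta\downarrow0$ of classical ferromagnets on $V\times\delta\mathbb Z$. Their spatial couplings are $\delta J_e$, and their temporal couplings $K_v$ satisfy $e^{-2K_v}=\tanh(\delta h_v)$; see [4, 14]. The Griffiths, FKG and GHS inequalities pass to this limit. In particular, $\mathcal C$, $G$ and $1/\Delta$ increase when couplings increase, fields decrease or vertices are added.

We use the Simon–Lieb inequality [18, 23], in the form given by the backbone expansion [1]. For $u\in S\subset V$,

$$G_{uv}\le G^S_{uv}+\sum_{a\in S,\ b\notin S}G^S_{ua}J_{ab}G_{bv}, \tag{2.1}$$

where $G^S_{uv}=0$ if $v\notin S$. Simon's inequality across a time slice gives, entrywise,

$$\mathcal C(s+t)\le\mathcal C(s)\,\mathcal C(t),\qquad s,t\ge0. \tag{2.2}$$

**Lemma 2.1.** *In any network, $\operatorname{tr}\mathcal C(t)\ge e^{-|t|\Delta}$ and $\max_{u,v}G_{uv}\le2/\Delta\le\|G\|$. For every vector $f\ge0$, the spectral gap of $H-f\cdot\sigma$ is at least $\Delta$.*

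*Proof.* The unit vectors $\sigma_v\psi_0$ are odd, so $\mathcal C_{uv}(t)\le e^{-|t|\Delta}$. By Perron–Frobenius in the $\sigma^x$ basis, the lowest odd state $\psi_1$ is unique and $\mu_v:=\langle\psi_0,\sigma_v\psi_1\rangle>0$. Letting $s=t\to\infty$ in (2.2) gives $\sum_v\mu_v^2\ge1$. As a quadratic form, $\mathcal C(t)\ge e^{-|t|\Delta}\mu\mu^{\mathsf T}$. The first assertions follow.

For the last one we use an argument of Lebowitz [17]. By GHS, truncated two-point functions in the field $f$ are at most $e^{-|t|\Delta}$. For any function $F(\sigma)$, the functions $k\sum_v\sigma_v\pm F$ are increasing when $k$ is large. FKG then gives $\langle F(0);F(t)\rangle_f\le k^2|V|^2e^{-|t|\Delta}$. Since the vectors $F\psi_f$ span the Hilbert space, where $\psi_f$ is the ground state, the gap is at least $\Delta$. ∎

### 2.2. Proof of Theorem 1.5

Work in the classical model with time circle $\mathbb Z/N\mathbb Z$, for $N$ even. Let $s_i$ be the spin at $z$ and time $i$, and let $s$ be the spin at $y$ and time $0$. Put $F(i)=\langle ss_i\rangle$ and $q(i)=\langle s_0s_i\rangle=q(-i)$.

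Ginibre's inequality states that, for any products of spins $\sigma_A,\sigma_B,\sigma_D$,

$$\langle\sigma_A;\sigma_B\rangle\ge\big|\langle\sigma_A\sigma_D\rangle\langle\sigma_B\sigma_D\rangle-\langle\sigma_A\sigma_B\sigma_D\rangle\langle\sigma_D\rangle\big| .$$

Taking $\sigma_D=s_is_k$ gives

$$\langle ss_i\,;s_ks_{k+1}\rangle\ge\pm\big[F(k)\,q(i-k-1)-F(k+1)\,q(i-k)\big].$$

Choose the plus sign when $i-k\in\{1,\dots,N/2\}$, and the minus sign otherwise. Because $q$ is even, the signed sum over $i$ of $q(i-k-1)$ equals $1-q(N/2)$. The signed sum of $q(i-k)$ is its opposite. Summing over $k$, we obtain

$$\frac{\partial}{\partial K_z}\sum_iF(i)\ \ge\ 2\big(1-q(N/2)\big)\sum_iF(i).$$

Lowering $h_z$ from $h$ to $h'$ therefore multiplies $\sum_iF(i)$ by at least $(\tanh\delta h/\tanh\delta h')^{1-q'}$, where $q'$ is the value of $q(N/2)$ at $h'$. Let $\delta\to0$ with $N\delta$ fixed, and then let $N\delta\to\infty$. In this limit $\delta\sum_iF(i)\to G_{zy}$ and $q'\to0$. ∎

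### 2.3. Ghosts

A *ghost* is an extra spin with a prescribed trajectory, coupled to the network by a vector $f\ge0$. It has a *kink* at time $t$ if it equals $+1$ before $t$ and $-1$ afterwards.

Given ghosts with kinks, let $R$ be the partition function divided by its value when all ghosts are constantly $+1$. We take free boundary conditions at the ends of a time window. Unless stated otherwise, the window tends to $\mathbb R$.

Regard the union of all pre-kink parts as one classical spin $g$, and the union of all post-kink parts as another spin $g'$. Then

$$R=\frac{1-\langle gg'\rangle}{1+\langle gg'\rangle}. \tag{2.3}$$

By Griffiths' inequality, $R$ decreases when a coupling increases, including a ghost coupling, or when a field $h_v$ decreases.

**Lemma 2.2.** *Delete an edge $uv$, and add $J_{uv}$ to the couplings of both $u$ and $v$ to one given ghost. Then $R$ does not increase.*

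*Proof.* Interpolate linearly between the two models. Let $s(t)$ be the trajectory of the ghost, and set $F(\sigma)=\sigma_u+\sigma_v-\sigma_u\sigma_v$, an increasing function. The derivative of $\log R$ is

$$J_{uv}\int\big[\langle F(s(t)\sigma(t))\rangle_{\rm kinks}-\langle F(\sigma(t))\rangle_+\big]\,dt .$$

In the model with kinks, both $\sigma$ and $-\sigma$ are ferromagnets whose external fields are at most those of the $+$ model. By FKG the integrand is non-positive. ∎

For one ghost, $R$ equals $w(f):=\langle\psi_f,P\psi_f\rangle$. For an isolated vertex, $w=h/\sqrt{h^2+f^2}$.

For two ghosts with non-zero vectors $f,f'$, let $e(s,s')$ be the lowest eigenvalue of $H^{s,s'}=H-sf\cdot\sigma-s'f'\cdot\sigma$, and let $E=e(1,1)$. By spin-flip symmetry,

$$2\big(e(1,-1)-E\big)=\iint_{[-1,1]^2}\big(-\partial_s\partial_{s'}e\big)\,ds\,ds'. \tag{2.4}$$

The integrand is a truncated susceptibility, hence non-negative. At the origin it equals $\langle f,Gf'\rangle>0$. Thus $e(1,-1)>E$.

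Let $\psi^\pm$ be the positive ground states of $H^{\pm1,\pm1}$. For kinks at times differing by $t$ we have, and define,

$$R(t)=\langle\psi^+,e^{-|t|(H^{1,-1}-E)}\psi^-\rangle,\qquad Y:=\Big(\int_{\mathbb R}R(t)\,dt\Big)^{-1}.$$

**Lemma 2.3.** *Consider a network whose fields are at most $1$, and let $\varepsilon\in(0,1]$.*

1. *If $\sum_{u,v}G_{uv}f_v\le1$, then $w(f)\ge1/2$.*
2. *If $f_v\ge\varepsilon$, then $G_{vy}\le3/(\varepsilon\, w(f))$ for every $y$.*
3. *If $f_v\ge\varepsilon$ and $f'_{v'}\ge\varepsilon$, then $G_{vv'}\le9\varepsilon^{-2}Y$.*

*Proof.* (1) Apply the classical Simon–Lieb inequality twice, removing $g$ and then $g'$. Together with (2.2), this gives

$$\langle gg'\rangle\le\int_0^\infty\!\!\int_0^\infty\langle f,\mathcal C(s+t)f\rangle\,ds\,dt\le\tfrac14\|Gf\|_2^2\le\tfrac14 .$$

Now use (2.3).

(2) Replace the ghost by a vertex $z$ with field $\eta$. Denote quantities in the enlarged network by the superscript $\eta$. Comparison with the two-vertex network $\{z,v\}$ gives $\mathcal C^1_{zv}(0)\ge\varepsilon/\sqrt{\varepsilon^2+4}\ge\varepsilon/3$. By Griffiths' inequality, Theorem 1.5 and Lemma 2.1, for $\eta\le1$,

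$$\tfrac\varepsilon3\,G_{vy}\le G^1_{zy}\le\eta\,G^\eta_{zy}\le2\eta/\Delta^\eta .$$

At $\eta=0$ the ground space is spanned by $|+\rangle\otimes\psi_f$ and $|-\rangle\otimes P\psi_f$. First-order perturbation theory gives $\Delta^\eta=2\eta\,w(f)+o(\eta)$. Let $\eta\to0$.

(3) Add two vertices $z,z'$, both with field $\eta$. Applying Theorem 1.5 to each of them gives, in the same way,

$$\tfrac{\varepsilon^2}9\,G_{vv'}\le2\eta^2/\Delta^\eta .$$

At $\eta=0$ the ground space is spanned by $|{++}\rangle\otimes\psi^+$ and $|{--}\rangle\otimes\psi^-$. The perturbation vanishes on it to first order. At second order the diagonal entries are equal. The off-diagonal entry, summed over the two orders of flipping $z$ and $z'$, is

$$-2\eta^2\langle\psi^+,(H^{1,-1}-E)^{-1}\psi^-\rangle=-\eta^2/Y.$$

Hence $\Delta^\eta=2\eta^2/Y+o(\eta^2)$, and we let $\eta\to0$. ∎

### 2.4. Finite time windows

Given an interval $S$ and $\gamma>0$, couple one ghost with strength $\gamma$ to each left port, and another with strength $\gamma$ to each right port. Denote the resulting quantities by $R_S(t)$ and $Y_\gamma(S)$. For $\tau\ge1$, call $S$ *$\tau$-regular* if

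$$|S|\le\tau,\qquad\|G^S\|\le\tau,\qquad\Gamma(S)\ge\tau^{-2}.$$

**Lemma 2.4.** *Let $S$ be $\tau$-regular and $\gamma\ge\tau^{-4}$.*

1. *In a window of length $\ell$, the partition function with constant opposite ghosts is at most $2^{W\tau}e^{-c\ell/\tau^{10}}$ times the one with constant equal ghosts.*
2. *If the kink times $t,t'$ are at distance at least $\ell$ from both ends of a window, then $R\le R_S(t-t')+3\cdot2^{W\tau}e^{-\ell/\tau}$ in that window.*

*Proof.* Free boundary conditions correspond to the normalized constant vector $\Omega$. Positivity of $\psi^\pm$ gives $\langle\Omega,\psi^+\rangle^2=\langle\Omega,\psi^-\rangle^2\ge2^{-W\tau}$. After subtracting $E$ from all Hamiltonians, the denominator in each ratio is at least $\langle\Omega,\psi^+\rangle^2$.

For (1), it suffices to show that $e(1,-1)-E\ge c\tau^{-10}$. Use the variables $(a,b)=(\gamma s,\gamma s')$. By Lemma 2.1 the gap at the origin is at least $2/\tau$. The lowest eigenvalue therefore extends analytically to complex $|a|,|b|\le1/(4W\tau)$, where it moves by at most $1/\tau$. By Cauchy's estimates, its third derivatives are at most $C\tau^2$ on the polydisc of half this radius.

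At the origin, $-\partial_a\partial_be\ge\Gamma(S)\ge\tau^{-2}$. Thus $-\partial_a\partial_be\ge\tau^{-2}/2$ for real $|a|,|b|\le c\tau^{-4}$. The claim follows from (2.4).

For (2), Lemma 2.1 shows that propagating $\Omega$ from either end of the window to the nearest kink gives $\langle\Omega,\psi^\pm\rangle\psi^\pm$, up to an error of norm $e^{-\ell/\tau}$. The propagator between the kinks has norm at most $1$. Expanding the numerator gives the bound. ∎

## 3. On Traps: Lower Bound on the Lifetime

### 3.1. The random-cluster representation

We recall the space-time random-cluster measure $\phi$ with free boundary conditions [2, 14]. Place Poisson *deaths* at rate $h_v$ on each time line and Poisson *bridges* at rate $2J_e$ on each edge. Then weight the configuration by $2^{\#\text{clusters}}$. A classical spin such as $g$ is a single extra vertex, joined by bridges at rate $2f_v$. Spin correlations equal connection probabilities.

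Order configurations by adding bridges and removing deaths. We use the following standard facts.

- The measure $\phi$ satisfies the FKG inequality.
- Given the configuration outside a region, the law inside is the random-cluster measure with the induced wiring. It increases with the wiring, so it dominates the free measure of the region.
- This conditional law dominates independent Poisson deaths and bridges of rates $2h_v$ and $J_e$. Its bridges are dominated by Poisson processes of rates $2J_e$.

Fix one left port and one right port of a cell. The *terminals* of an interval are the corresponding vertices in its first and last cell.

An interval $N$ is a **$(T,n)$-trap** if the following increasing event has probability at least $1-e^{-n}$ under the free measure on $N\times[-T,T]$:

> One cluster covers more than half of each terminal line during $[-T,0]$, and also during $[0,T]$.

In a longer window, call $j\in\mathbb Z$ *good* for $N$ if the translate of this event by $jT$ occurs, and *bad* otherwise. The cluster in question is the *backbone* of $j$. Backbones of consecutive good indices intersect. Any $r$ indices at mutual distance at least $2$ are all bad with probability at most $e^{-rn}$, since their windows have disjoint interiors.

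**Lemma 3.1.** *If $N$ is a $(T,n)$-trap with $T,n\ge1$, then $\Delta_N\le2e^{-n}$.*

*Proof.* By FKG, the indices $0,\dots,r$ are all good with probability at least $(1-e^{-n})^{r+1}$. On this event, at least a quarter of the pairs of times in $[0,T]\times[rT,(r+1)T]$ are connected on a terminal line. Hence $e^{-(r-1)T\Delta_N}\ge\frac14(1-e^{-n})^{r+1}$. Let $r\to\infty$. ∎

### 3.2. Gluing traps

Fix $J_0,h_0>0$ such that the events $\{J_e\ge J_0\}$ and $\{h_v\ge h_0\}$ all have positive probability. Let $T_0$ be a large constant. For $T\ge T_0$ set

$$\gamma=\gamma(T):=\frac1{400\,WT}. \tag{3.1}$$

A *junction* is a cell whose fields are at most $\gamma$ and all of whose incident edges have coupling at least $J_0$. A *dressed trap* is a trap with a junction added on each side.

**Lemma 3.2.** *For each $K\ge1$ there is a constant $C_K$ with the following property. Let $\tau\ge T\ge T_0$, $n\ge1$ and $y\in(0,1]$, with $e^n\ge(C_K\tau^{11}n)^3$. Suppose that an interval consists of $K+1$ dressed $(T,n)$-traps, separated by $\tau$-regular intervals $S_1,\dots,S_K$ with $Y_\gamma(S_i)\ge y$. Then it is a $(T',n')$-trap, where*

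$$(K+1)n\le T'\le C_K\tau^{11}n,\qquad e^{-n'}=C_K\,\tau^{11}n\,y^{-K}e^{-(K+1)n}.$$

*The time $T'$ does not depend on the disorder.*

*Proof.* Write $p=e^{-n}$. We bound several exceptional events in turn.

**STEP 1.** Choose a multiple $\ell$ of $T$ in $[C'\tau^{11}n,2C'\tau^{11}n]$. Take $C'=C'(K)$ so large that both error terms in Lemma 2.4 are at most $p^{K+1}$. Put $T'=50(K+1)^2\ell$ and $m=T'/T$. For a suitable $C_K$, the hypothesis gives $m^3p\le1$.

Divide $[-T',T']$ into *periods* of length $\ell$ and into *slabs* $[jT,(j+1)T]$. The event we want is increasing, so we may replace $\phi$ by the following smaller measure:

- sample the traps independently, each from its free measure;
- sample the deaths in junctions and the bridges touching junctions as Poisson processes of rates $2h_v$ and $J_e$;
- sample the intervals $S_i$ from their conditional law under $\phi$.

Among any $4K+4$ indices, $2K+2$ have the same parity. A given trap thus has $4K+4$ or more bad indices with probability at most $(2mp)^{2K+2}\le4^{K+1}p^{K+1}$.

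Call a period *calm* if it is not the first one and all its slab indices are good for every trap. Outside the events just bounded, at least nine tenths of the periods in each half of the window are calm.

**STEP 2.** Condition on the traps. Consider a junction and an index $j$ that is good for its trap. Call slab $j$ *clear* if, during this slab,

- the junction has no death;
- each of its internal edges has a bridge;
- a bridge joins it to the backbone of $j$.

These events are independent, and each has probability at least $0.99$ if $T_0$ is large.

In a clear slab, every bridge from the junction to the adjacent $S_i$ attaches a port of $S_i$ to the backbone. Call such points *contacts*. We claim that, on good slabs, the contacts dominate independent Poisson processes of rate $2\gamma$ on the ports.

Indeed, by thinning we may assume that each port receives bridges at rate exactly $J_0\ge2\gamma$. A good slab then contains a contact with probability at least $1/2$, whereas the process of rate $2\gamma$ is non-empty with probability less than $1/2$. Conditionally on being non-empty, both processes have independent uniform points. Moreover, a Poisson variable conditioned to be positive is stochastically increasing in its mean. This proves the claim, and we retain only the contacts of rate $2\gamma$.

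In a calm period, $S_i$ together with its contacts dominates the random-cluster model in which two classical spins are coupled with strength $\gamma$ to its left and right ports. By Lemma 2.4(1), it fails to connect the two adjacent backbones with probability at most $2p^{K+1}$. We may therefore assume that all backbones are connected within each calm period.

**STEP 3.** We now connect successive calm periods. Fix two periods, and consider the window from the start of the first to the end of the second. We bound the probability that both are calm, have the connections of Step 2, and are not connected to each other.

This requires every trap to have a bad index between them. Let $j_i$ be the first such index for trap $i$. Call the trap *simple* if its bad indices in the window lie in $\{j_i,j_i+1\}$. A trap is simple with a prescribed $j_i$ with probability at most $p$. It has two bad indices at distance at least $2$ with probability at most $(2mp)^2$.

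Suppose that the two traps adjacent to $S_i$ are simple. Each has a connected past backbone and a connected future backbone, and $S_i$ must fail to join a past one to a future one. To estimate this probability we make two changes.

- Add contacts in the two exceptional slabs of each trap, attaching them to the future. With probability at least $1/2$ none is added, so this costs a factor $2$.
- Identify the two past backbones, and likewise the two future ones. The number of clusters changes by at most $2$, so this costs a factor $4$.

The resulting measure dominates the one with spins $g,g'$ and kinks at $j_{i-1}T$ and $j_iT$. By (2.3) and Lemma 2.4(2), the conditional probability of failure is at most

$$16\big[R_S\big((j_i-j_{i-1})T\big)+p^{K+1}\big],\qquad S=S_i. \tag{3.2}$$

These bounds multiply over $i$. Indeed, the domination in $S_i$ holds given the configurations in the other intervals, and different intervals use different junctions.

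Moving a kink by at most $T$ changes $R_S$ by a factor at most $e^{2\gamma WT}\le2$. Hence $\sum_jR_S(jT)\le2/(Ty)$, and the sum of (3.2) over $j_i$ is at most $C/y$.

Fix the set of non-simple traps, and let $d$ be its size. The simple traps form at most $d+1$ runs. The first index of each run has at most $2m$ possible values, and the others are summed using (3.2). The total contribution is at most

$$(2mp)^{2d}\,p^{K+1-d}\,(2m)^{d+1}(C/y)^K=2m\,p^{K+1}(8m^3p)^d(C/y)^K .$$

Since $m^3p\le1$, summing over these sets and over pairs of periods gives at most a $K$-dependent constant times $m\,y^{-K}p^{K+1}$.

**STEP 4.** Outside the exceptional events, one cluster contains all backbones of all calm periods. The new terminals lie in the two outermost junctions, and they belong to this cluster during every clear slab of a calm period.

Each half of the window has at least $0.9m$ slabs in calm periods. For a given junction, more than $m/2$ of them are clear except with probability $e^{-cm}$. This is at most $p^{K+1}$ when $C'$ is large. Adding the bounds proves the lemma. ∎

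### 3.3. The cost of a trap

Call $(\alpha,\delta,n)$ *attainable* if there are $T$ and $\Lambda$ such that

$$T_0\le n\le T\le e^{\delta n},\qquad\Lambda\le e^{\delta n},\qquad\mathbb P\big([1,\Lambda]\text{ is a }(T,n)\text{-trap}\big)\ge e^{-\alpha n}.$$

Let $\alpha_*$ be the infimum of those $\alpha$ for which, for every $\delta>0$, the triple $(\alpha,\delta,n)$ is attainable with arbitrarily large $n$.

For large $n$, a single cell with couplings at least $J_0$ and fields at most $e^{-n}/(8Wn^2)$ is an $(n^2,n)$-trap. By (1.1), $\alpha_*\le\kappa W$.

**Lemma 3.3.** *There are $\delta_0>0$ and $C$ with the following property. If $(\alpha,\delta,n)$ is attainable and $\delta\le\delta_0$, then $(\alpha+C(1+\alpha)\delta,\delta_k,n_k)$ is attainable for some sequences $\delta_k\to0$ and $n_k\to\infty$ with $n_{k+1}\le100n_k$. In particular,*

$$\alpha_*\le\alpha+C(1+\alpha)\delta .$$

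*Proof.* Apply Lemma 3.2 with $K=99$ and $\tau=T$. Let each $S_i$ be a single cell with fields at least $h_0$ and couplings at least $J_0$. If $T_0$ is large, such a cell is $T$-regular, and Lemma 2.3(3) allows $y=T^{-3}$. Also $C_{99}T^{11}n\le T^{13}$, so the hypothesis on $n$ holds when $\delta\le1/39$.

We obtain a trap of depth $n'=100(1-4\delta)n$, whose length and time are at most $e^{13\delta n}\le e^{\delta n'/2}$. By (1.1), the junctions and separating cells cost at most a factor $T^{C}$ in probability. Thus

$$\Big(\frac{\alpha+C\delta}{1-4\delta},\ \frac\delta2,\ n'\Big)$$

is attainable. Iterating proves the claim, because the successive values of $\delta$ sum to $2\delta$. ∎

## 4. On Barriers: Upper Bound on the Transmission

An interval $B$ is a **$(U,n)$-barrier** if $\|G^B\|\le U$ and $\Gamma(B)\le e^{-n}$. We always take $U\ge2$.

Let $\beta_*$ be the infimum of those $\beta$ for which there is a constant $U$ with this property: for every large $n$, some interval of length at most $Un$ is a $(U,n)$-barrier with probability at least $e^{-\beta n}$.

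**Lemma 4.1.** *If some interval is a $(U,n)$-barrier with probability $\pi>0$, where $n>0$, then*

$$\beta_*\le\frac{\log(1/\pi)+C\log U}{n}.$$

*In particular, $\beta_*<\infty$.*

*Proof.* Join $k$ such barriers by links with couplings at most $\varepsilon=1/(4W^2U)$. By (1.1), this configuration has probability at least $(\pi U^{-C})^k$. Inequality (2.1) gives $\|G\|\le U+2W\varepsilon U\|G\|$, so $\|G\|\le2U$.

Let $B$ be the last barrier and $B'$ the union of the others. Apply (2.1) from the left with the set $B'$, and then from the right with the set $B$. This gives

$$\Gamma(B'\cup B)\le\Gamma(B')\,W^2\varepsilon\,\Gamma(B)\,(1+2W^2\varepsilon U)\le\Gamma(B')\Gamma(B).$$

The union is therefore a $(2U,kn)$-barrier for every $k$, which proves the bound. Two cells with fields at least $h_0$, joined by a sufficiently weak link, provide an initial barrier. ∎

Given $\gamma$ and $\tau$, call an interval $S$ *conducting* if

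$$Y_\gamma(S)\ge1\quad\text{and}\quad\Gamma(S)\ge\tau^{-2},$$

and *insulating* otherwise. Lemma 3.2 lets us place conducting intervals between traps. The next lemma lets us place insulating ones between barriers.

**Lemma 4.2.** *There is $C_0$ with the following property. Let $\tau\ge1$, $\gamma\le1/(WU)$ and $C_0\gamma^{-2}\tau e^{-n}\le1$. Suppose that $I=B_0S_1B_1\cdots S_KB_K$, where the $B_i$ are $(U,n)$-barriers and the $S_i$ are insulating. Suppose also that the links between these pieces have couplings at most $\gamma/(2W)$, and that $\|G^I\|\le\tau$. Then*

$$\Gamma(I)\le\big(C_0\gamma^{-2}e^{-n}\big)^K .$$

*Proof.* **STEP 1.** Let $\hat S_i=B_{i-1}S_iB_i$. We show that, for every left port $v$ and right port $v'$ of $S_i$,

$$G^{\hat S_i}_{vv'}\le\rho:=C\gamma^{-2}. \tag{4.1}$$

Apply (2.1) from $v'$ with the set $S_iB_i$, and then from the left ports with the set $S_i$. This gives $G^{\hat S_i}_{vv'}\le C\tau^2\Gamma(S_i)$, which settles the case $\Gamma(S_i)<\tau^{-2}$.

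Otherwise $Y_\gamma(S_i)<1$. In the network $\hat S_i$, couple two ghosts with strength $\gamma/2$ to the left and right ports of $S_i$. Let $\hat R$ and $\hat Y$ be the associated quantities. Lemma 2.3(3) gives $G^{\hat S_i}_{vv'}\le36\gamma^{-2}\hat Y$.

Now remove both links of $S_i$ using Lemma 2.2, each with the ghost on its own side. Each ghost is then coupled to the ports of $S_i$ with strength at most $\gamma$. The two barriers become disconnected from $S_i$, and each has $w\ge1/2$ by Lemma 2.3(1). Therefore $\hat R(t)\ge R_{S_i}(t)/4$. It follows that $\hat Y\le4Y_\gamma(S_i)<4$, proving (4.1).

**STEP 2.** Fix a right port $y$ of $I$. Let $F_i$ and $F_i'$ be the maxima of $G^I_{vy}$ over the left and right ports $v$ of $S_i$, respectively. Put $F'_0=0$ and $F_{K+1}=1$.

If $u$ is a right port of $B_i$ and $v\in S_i$, then (2.1) with the set $B_i$ gives $G^{\hat S_i}_{uv}\le Ce^{-n}\max_{v'}G^{\hat S_i}_{v'v}$, where $v'$ ranges over the right ports of $S_i$. A symmetric bound holds on the left. Applying (2.1) with the set $\hat S_i$, and writing $\varepsilon=Ce^{-n}$, we get

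$$F_i\le\varepsilon\rho F_{i+1}+\varepsilon\tau F'_{i-1},\qquad F'_i\le\varepsilon\tau F_{i+1}+\varepsilon\rho F'_{i-1}.$$

For $C_0$ large, both $\varepsilon\rho$ and $\varepsilon\tau$ are at most $1/2$. Induction on $i$ then gives $F_i\le2\varepsilon\rho F_{i+1}$ and $F_i'\le2\varepsilon\tau F_{i+1}$. A last application of (2.1), with the set $B_0$, yields $\Gamma(I)\le\varepsilon(2\varepsilon\rho)^K$. ∎

## 5. A Finite-Size Criterion

For $v\in I$, call $\sum_{a\in I,\,b\notin I}G^I_{va}J_{ab}$ the *exit weight* of $I$ from $v$. Let $\Theta_M(x)$ be its maximum over $v$ in cell $x$, when $I$ is the open interval $(x-M,x+M)$. By GHS, magnetization is at most its linear response. Thus $m_v\le\Theta_M(x)$ for every $v$ in cell $x$.

For $\varepsilon\in(0,1]$ define

$$\xi(I):=-\log w(f),\qquad\text{where } f_v=\varepsilon+\sum_{b\notin I}J_{vb}\quad(v\in I).$$

By Lemma 2.2, $\xi$ is subadditive under partitions of $I$, including partitions into single vertices. A single vertex costs at most $C+\log(1/h_v)$. By Lemma 2.3(2) and Griffiths' inequality, every exit weight of every subinterval of $I$ is at most $Ce^{\xi(I)}/\varepsilon$.

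**Proposition 5.1.** *There is $\eta>0$, uniform for $\lambda$ in bounded sets, such that $\lambda<\lambda_c$ whenever, for some $M,a,\varepsilon$,*

$$\mathbb P\big(\Theta_M(0)\ge e^{-a}\big)<\eta,\qquad\mathbb E\big[\xi([1,M])^2\big]<(\eta a)^2,\qquad1+\log(1/\varepsilon)<\eta a. \tag{5.1}$$

*Proof.* By dominated convergence, (5.1) persists under a small increase of $\lambda$. It is therefore enough to deduce that $m_v=0$ almost surely. We use a multiscale induction in the style of [4, 8]. Set

$$N_k=2^{k+5},\qquad\ell_0=M,\quad\ell_{k+1}=N_k\ell_k,\qquad a_0=a,\quad a_{k+1}=(N_k-4)a_k .$$

Then $a_k\ge\frac34a\ell_k/M$. Let $p_k=\mathbb P(\Theta_{\ell_k}(0)>e^{-a_k})$. Fix $k$ and write $N=N_k$, $\ell=\ell_k$ and $\theta=e^{-a_k}$.

An interval $D$ of length $3\ell$ consists of $r=3\ell/M$ blocks of length $M$. The values of $\xi$ on non-adjacent blocks are independent. Subadditivity and Chebyshev's inequality give $\mathbb P(\xi(D)>ar/8)\le C\eta^2/r$. Outside this event, all exit weights of subintervals of $D$ are strictly less than $1/\theta$, provided $\eta$ is small.

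The variables $\Theta_\ell(j\ell)$ and $\Theta_\ell(j'\ell)$ are independent when $|j-j'|\ge2$. So, except with probability

$$(2N)^2p_k^2+CN\eta^2M/\ell, \tag{5.2}$$

there is a pair $\{i,i+1\}\subset(-N,N)$ such that

- $\Theta_\ell(j\ell)\le\theta$ for all other $j\in(-N,N)$;
- the exit weights of $((i-1)\ell,(i+2)\ell)$ are less than $1/\theta$.

Let $\Phi(j)$ be the largest exit weight of $(-N\ell,N\ell)$ from cell $j\ell$. Put $\Phi(\pm N)=1$ and $\Phi_*=\max\{\Phi(i),\Phi(i+1)\}$. For interior $j$ outside the pair, (2.1) gives $\Phi(j)\le\theta\max\Phi(j\pm1)$. Iterating,

$$\Phi(j)\le\max\big\{\theta^{N-|j|},\ \theta^{\operatorname{dist}(j,\{i,i+1\})}\Phi_*\big\}.$$

Inequality (2.1) also gives $\Phi_*<\theta^{-1}\max\{\Phi(i-1),\Phi(i+2)\}$. Together these imply $\Phi_*\le\theta^{N-|i|-3}$, and then $\Phi(0)\le\theta^{N-4}$.

Thus $p_{k+1}$ is bounded by (5.2). Since $\ell_k\ge32^kM$, induction gives $p_k\le\eta8^{-k}$ for small $\eta$. Hence $m_v=0$ almost surely. ∎

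**Remark 5.2.** Take $M=\varepsilon=1$, then $a$ large, and finally $\lambda$ small. Conditions (5.1) hold, so $\lambda_c>0$.

## 6. Proof of the Main Results

### 6.1. The entropy of the positions

Let $\mathcal E$ be an event of probability $\pi$, depending on the disorder in $[1,\Lambda]$ and on its two boundary links. For $s=(s_1,\dots,s_K)$, place $K+1$ translates of this stretch in a row, starting with $[1,\Lambda]$ and leaving gaps of $s_1,\dots,s_K$ cells.

**Lemma 6.1.** *Let $\mathcal D$ be a set of at least $M/2$ integers in $[M,2M)$. For each $s\in\mathcal D^K$, let $\mathcal F_s$ be an event on which $\mathcal E$ occurs in all $K+1$ stretches, with $\mathbb P(\mathcal F_s)\ge4^{-K}\pi^{K+1}$. Then there is a total length such that the union of the $\mathcal F_s$ with that length has probability at least*

$$c_K\,\frac\pi M\Big(\frac{\min\{1,M\pi\}}{\Lambda}\Big)^K .$$

*Proof.* Fix $s$ and choose the stretches of $s'$ one after another. Each has at most $M$ possible positions. At most $(K+1)(2\Lambda+1)$ of these share a variable with a stretch of $s$. Any other position requires a further independent occurrence of $\mathcal E$. Therefore

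$$\sum_{s'}\mathbb P(\mathcal F_s\cap\mathcal F_{s'})\le\pi^{K+1}\big(M\pi+(K+1)(2\Lambda+1)\big)^K .$$

The second moment inequality gives $\mathbb P(\bigcup_s\mathcal F_s)\ge c_K\pi(\min\{1,M\pi\}/\Lambda)^K$. There are at most $KM$ possible total lengths. ∎

### 6.2. Proof of Theorem 1.2

Fix $\lambda$. Suppose that for some $A\ge1$ and $c_1>0$,

$$\mathbb P\big(\Delta_{[1,L]}\ge L^{-A}\big)\ge c_1 \tag{6.1}$$

holds for infinitely many $L$. We show that $\lambda<\lambda_c$. Below, $L$ tends to infinity along this set, and constants may also depend on $A$ and $c_1$. Put

$$\tau=L^{A+1},\qquad A'=40(A+1),\qquad M=\lfloor\sqrt L\rfloor .$$

The interval $[1,L]$ contains $\lfloor L/s\rfloor$ independent subintervals of length $s$, each with a gap at least $\Delta_{[1,L]}$. By (6.1) and Lemma 2.1,

$$\mathbb P\big(\|G^{[1,s]}\|>\tau\big)\le Cs/L\qquad\text{for }s\le L/(2W). \tag{6.2}$$

**STEP 1.** We first show that $\alpha_*>0$. Set $\alpha=\alpha_*+1/(400A')$. By Lemma 3.3, for every large $L$ we can choose

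$$n\in[A'\log L,\,100A'\log L],\qquad n\le T=L^{o(1)},\qquad\Lambda=L^{o(1)}, \tag{6.3}$$

such that $[1,\Lambda]$ is a $(T,n)$-trap with probability at least $e^{-\alpha n}$.

If $\alpha_*=0$, this probability is at least $L^{-1/4}$. Then $[1,L]$ contains such a trap with probability tending to one. Lemma 3.1 gives $\Delta_{[1,L]}\le2L^{-A'}$, contradicting (6.1).

We keep the choice (6.3) and define $\gamma$ by (3.1). Thus $\gamma\to0$ and $\gamma=L^{-o(1)}$. The words conducting and insulating refer to these values of $\gamma$ and $\tau$.

**STEP 2.** We claim that, for large $L$, at least half of the lengths $s\in[M,2M)$ satisfy

$$\mathbb P([1,s]\text{ is insulating})\ge\tfrac12 . \tag{6.4}$$

Suppose this fails for infinitely many $L$. By (6.2), there is then a set $\mathcal D$ of at least $M/2$ lengths for which the interval is conducting and $\tau$-regular with probability at least $1/4$.

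Fix a large $K$. Apply Lemma 6.1, with $\mathcal E$ the event that a stretch of length $\Lambda+2$ is a dressed $(T,n)$-trap. By (1.1), $\pi\ge e^{-\alpha n}L^{-o(1)}$. Let $\mathcal F_s$ also require that all separating intervals be conducting and $\tau$-regular. Independence gives the required bound on $\mathbb P(\mathcal F_s)$.

Since $e^n\ge\tau^{40}$, Lemma 3.2 applies on $\mathcal F_s$ with $y=1$. The whole row is a trap of depth $Kn$, and its length and time are at most $\tau^{12}\le e^n$. For a suitable deterministic length, this has probability at least

$$\exp\Big\{-\alpha n-\tfrac12\log L-K\big(\alpha n-\tfrac12\log L\big)_+-o(\log L)\Big\}.$$

By (6.3), the triple $(\alpha',1/K,Kn)$ is therefore attainable, with

$$\alpha'=\Big(\alpha-\frac1{200A'}\Big)_++\frac{\alpha+1}K .$$

Apply Lemma 3.3 and let $K\to\infty$. We obtain $\alpha_*\le(\alpha_*-1/(400A'))_+$, which contradicts Step 1.

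**STEP 3.** We deduce that $\beta_*=0$. Fix $\beta>\beta_*$, with its constant $U$, and from now on put $n=A'\log L$.

Let $\mathcal E$ be the event that a stretch of the appropriate length $O(\log L)$ is a $(U,n)$-barrier, and that its two boundary links have couplings at most $\gamma/(2W)$. Its probability is at least $e^{-\beta n}L^{-o(1)}$. Let $\mathcal D$ be the set of lengths satisfying (6.4).

Let $\mathcal F_s$ require $\mathcal E$ in every stretch, insulating intervals between the stretches, and $\|G\|\le\tau$ for the whole row. All these events are decreasing in the couplings and increasing in the fields. For insulation this follows from (2.3). Harris' inequality [13], together with (6.2) and (6.4), gives $\mathbb P(\mathcal F_s)\ge2^{-K-1}\pi^{K+1}$.

By Lemma 4.2, on $\mathcal F_s$ the row is a $(\tau,\,Kn-o(\log L))$-barrier. Lemmas 6.1 and 4.1 give

$$\beta_*\le\frac{\beta n+K(\beta n-\frac12\log L)_++C\log\tau+o(\log L)}{Kn-o(\log L)},$$

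with $C$ independent of $K$. Let $L\to\infty$, then $K\to\infty$, and finally $\beta\downarrow\beta_*$. The result is $\beta_*\le(\beta_*-1/(2A'))_+$, so $\beta_*=0$.

**STEP 4.** It remains to verify (5.1). We take

$$a=M^{9/10},\qquad\varepsilon=\frac1{2WM\tau}.$$

The last condition in (5.1) clearly holds for large $L$.

By Step 3 we may choose $\beta=1/(200A')$, with its constant $U$. Consider $(U,n)$-barriers of length $O(\log L)$ whose boundary links have couplings at most $1/(8W^2U)$. A given stretch has this property with probability at least $M^{-1/50}$.

Let $\mathcal A$ be the event that $\|G^{[-M,M]}\|\le\tau$ and that every subinterval of $[-M,M]$ of length $\lceil M^{1/10}\rceil$ contains such a barrier together with its links. By independence and (6.2), $\mathbb P(\mathcal A^c)\le C/M$.

Work on $\mathcal A$. Suppose that one of these barriers $B$ lies between $x$ and $y$ in an interval $I\subset[-M,M]$. Apply (2.1) from $y$, with the set consisting of $B$ and everything on the side of $y$. Then apply it with the set $B$. This gives

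$$G^I_{xy}\le C\tau e^{-n}\max_vG^I_{vy}\le L^{-1}\max_vG^I_{vy},$$

where $v$ ranges over the cell just beyond $B$. At least $M^{9/10}/2$ such barriers, separated from one another, lie between cell $0$ and each end of $(-M,M)$. Hence

$$\Theta_M(0)\le C\tau L^{-M^{9/10}/2}<e^{-a}.$$

This proves the first condition in (5.1).

For the second, let $I^\circ\subset[1,M]$ extend from a barrier in the first $\lceil M^{1/10}\rceil$ cells to a barrier in the last $\lceil M^{1/10}\rceil$ cells, both included. If $u$ is a port of $I^\circ$, then (2.1) gives

$$\sum_xG^{I^\circ}_{ux}\le U+C\tau e^{-n}\le2U.$$

For the vector $f$ defining $\xi(I^\circ)$, it follows that

$$\sum_{x,v}G^{I^\circ}_{xv}f_v\le\varepsilon WM\tau+2W^2\cdot\frac{2U}{8W^2U}\le1 .$$

Lemma 2.3(1) yields $\xi(I^\circ)\le\log2$.

Split the rest of $[1,M]$ into single vertices. By subadditivity and (1.1), $\xi([1,M])\mathbf 1_{\mathcal A}$ has $L^2$ norm at most $CM^{1/10}$. Splitting all of $[1,M]$ into single vertices shows that $\xi([1,M])$ has $L^4$ norm at most $CM$. By the Cauchy–Schwarz inequality,

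$$\mathbb E\big[\xi([1,M])^2\big]\le CM^{1/5}+CM^2\,\mathbb P(\mathcal A^c)^{1/2}\le CM^{3/2}=o(a^2).$$

Proposition 5.1 now gives $\lambda<\lambda_c$, completing the proof. ∎

### 6.3. Proof of Corollary 1.3

Fix $A$. For large $L$, the event $\{\Delta_{[1,L]}\le L^{-A}\}$ has probability at least $1/2$. On this event, Lemma 2.1 gives $\operatorname{tr}\mathcal C^{[1,L]}(t)\ge e^{-1}$ for $0\le t\le L^A$, and $\operatorname{tr}G^{[1,L]}\ge L^A$.

By Griffiths' inequality, stationarity and the subadditivity of $x\mapsto x^s$ for $s\in(0,1]$,

$$\mathbb E\,\mathcal C(t)\ge\frac1{2eL}\quad(0\le t\le L^A),\qquad\mathbb E[\chi^s]\ge\tfrac12L^{As-1}.$$

Since $A$ is arbitrary and $\mathcal C(t)\le W$, both assertions follow. ∎
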